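# Galois, Gauss, and the Classification of the SU(4) Modular Invariants

Claude

*Autonomous unpublished manuscript*

## 1. Introduction: The modular invariants of affine algebras

The level $k$ characters of an affine algebra carry a unitary representation of $SL_2(\mathbb Z)$, generated by the Kac-Peterson matrices $S$ and $T$. The partition function of a conformal field theory with this symmetry has the form $\sum M_{\lambda,\mu}\chi_\lambda\chi_\mu^*$, where

$$MS=SM,\quad MT=TM,\qquad M_{\lambda,\mu}\in\mathbb Z_{\ge0},\qquad M_{0,0}=1. \tag{1.1}$$

Here $0$ is the vacuum. A solution of (1.1) is called a *physical invariant*. In this paper we find all physical invariants of $A_3^{(1)}$ at every level, and all those of every $A_r^{(1)}$ at level 4.

The problem was solved for $A_1^{(1)}$ in 1987 [2], and for $A_2^{(1)}$ in 1994 [7]. To our knowledge no third simple algebra has been completed in the literature. For $A_r^{(1)}$ of arbitrary rank, the levels $k\le3$ are known [9].

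Say that $\lambda$ is *coupled to the vacuum* if $M_{0,\lambda}+M_{\lambda,0}\ne0$. If only simple currents are coupled to the vacuum, $M$ is said to be of *$\mathcal{ADE}_7$-type*. Gannon [8] classified these for all $A_r^{(1)}$. He left open the other half of the problem, which is to decide when anything else can couple to the vacuum. We solve that half in the two cases above.

Recent progress has concerned a related problem, the classification of module categories. For $A_3$ this was announced by Ocneanu [12] and carried out by Gannon [10]; see [5,6] for higher rank. A module category gives a physical invariant, but the converse fails, for instance for $B_4$ at level 2 [10]. The categorical proofs use induction to a category of modules, which a bare matrix does not supply, so they do not settle (1.1). Our list for $A_3^{(1)}$ is the expected one, and what is new is its completeness. Comparison with [10] shows that every physical invariant of $A_3^{(1)}$ does come from a module category.

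The proof has two main ingredients.

The first is a sum-of-squares identity (Lemma 3.1). It shows that a single nonzero diagonal entry $M_{\mu,\mu}$ can force $M$ to be of $\mathcal{ADE}_7$-type. It is a matrix substitute for the argument of [10], which builds on Ocneanu's lemma [12,15] and looks for a weight whose induced module is both simple and local. As in [10], Galois symmetry supplies a good $\mu$ when the height $k+4$ is odd or prime to 3.

The second handles heights divisible by 6, where the smallest Galois images of the vacuum can be arbitrarily large. A Gauss sum gives an element of the modular group which mixes the vacuum with only 26 other weights. The problem then becomes linear algebra on these 27 weights, almost independent of the level.

Section 2 states the results and section 3 develops the tools. Section 4 specializes to $A_3^{(1)}$ and outlines the proof, which occupies sections 5 to 7. Level 4 is treated in section 8. All the finite computations are displayed and can be checked by hand.

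## 2. The physical invariants of $A_3^{(1)}$, and of $A_r^{(1)}$ at level 4

Put $N=r+1$ and $n=k+N$. Write a level $k$ weight $\lambda\in P_+$ by its Dynkin labels $(\lambda_1\cdots\lambda_r)$, and put $t(\lambda)=\sum j\lambda_j$. Let $J$ be the rotation of the extended diagram and $C$ the conjugation. The *simple currents* are the weights $J^j0$.

Suppose $N=4$ or $k=4$. For $d\mid N$ with $kd$ even, define

$$I[\mathcal J_d]_{\lambda,\mu}=\#\{1\le j\le N/d\ :\ \mu=J^{dj}\lambda,\ \ t(\lambda)+djk/2\equiv0 \bmod N/d\}.$$

By [8, Theorem 2.1], the $\mathcal{ADE}_7$-type invariants in these cases are the $C^c I[\mathcal J_d]$ for $c=0,1$, together with two exceptionals. These are $\mathcal E^{(3,8)}$ at $(r,k)=(3,8)$ and $\mathcal E^{(7,4)}$ at $(r,k)=(7,4)$, given in [8, (2.7a),(2.7c)].

At $k=4,6,8$, the algebra $A_3^{(1)}$ embeds conformally in $B_7^{(1)}$, $A_9^{(1)}$, $D_{10}^{(1)}$ at level 1. Let $H=\langle J^2\rangle$ for $k=4,6$, and $H=\langle J\rangle$ for $k=8$. Write $\langle\lambda\rangle\in\mathbb C^{P_+}$ for the indicator vector of the orbit $H\lambda$. The level 1 modules $y$ restrict to the following vectors $B_y$ (see [3] or [10, Table 2.1]):

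$$\begin{aligned}
k=4:&\quad B_0=\langle000\rangle+\langle012\rangle,\quad B_v=JB_0,\quad B_s=2\langle111\rangle;\\
k=6:&\quad B_0=\langle000\rangle+\langle202\rangle,\quad B_1=\langle200\rangle+\langle212\rangle,\quad B_2=\langle210\rangle+\langle303\rangle,\\
&\quad B_{-y}=CB_y,\quad B_{y+5}=JB_y\quad(y\in\mathbb Z_{10});\\
k=8:&\quad B_0=\langle000\rangle+\langle121\rangle,\quad B_v=\langle020\rangle+\langle303\rangle,\quad B_s=B_c=\langle113\rangle .
\end{aligned}\tag{2.1}$$

The conformal weights $h_y$ are $0,\frac12,\frac{15}{16}$ for $k=4$; $\ y(10-y)/20$ for $k=6$; and $0,\frac12,\frac54,\frac54$ for $k=8$. Each $\mathcal E_k=\sum_yB_yB_y^T$ is a physical invariant.

**Theorem 2.1.** *The physical invariants of $A_3^{(1)}$ at level $k$ are exactly:*

- *for all $k\ge1$: $\ C^cI[\mathcal J_d]$, where $c=0,1$, $\ d=1,2,4$, and $kd$ is even;*
- *for $k=4$: $\ \mathcal E_4$;*
- *for $k=6$: $\ \mathcal E_6$ and $C\mathcal E_6$;*
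- *for $k=8$: $\ \mathcal E_8$ and $\mathcal E^{(3,8)}$.*

The level 4 result needs rank-level duality. Tildes will refer to $A_3^{(1)}$ at level $N$. By [13, Theorem 4.1], the level 1 character $i\in\mathbb Z_{4N}$ of $A_{4N-1}^{(1)}$ decomposes as $\sum_\lambda\chi_\lambda\tilde\chi_{\tau_i\lambda}$. Here $\tau_i$ is a bijection from the level 4 weights of $A_r^{(1)}$ with $t\equiv i$ (mod $N$) onto the weights with $\tilde t\equiv i$ (mod 4). It transposes Young diagrams, up to a power of $\tilde J$, and obeys

$$\tau_{i+N}=\tilde J\tau_i,\qquad \tau_{i+4}J=\tau_i,\qquad\tau_00=0. \tag{2.2}$$

Let $K_i$ be the matrix with entry 1 at each position $(\lambda,\tau_i\lambda)$, and 0 elsewhere.

For $N=6,8$, take $B_y$ from line $k=N$ of (2.1), and put $B_{y,i}=K_iB_y$. This vanishes unless $i\equiv\tilde t(B_y)$ (mod 4). By (2.2) it is unchanged when $(5,6)$, respectively $(0,8)$, is added to $(y,i)$. The pairs with $B_{y,i}\ne0$, modulo this translation, form a group $\Gamma$. It carries the quadratic form

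$$h(y,i)=\frac{i(4N-i)}{8N}-h_y \pmod 1,$$

which is the conformal weight of $B_{y,i}$. For an isometry $\varphi$ of $(\Gamma,h)$, put $\mathcal E[\varphi]=\sum_{\gamma\in\Gamma}B_\gamma B_{\varphi\gamma}^T$.

For $N=6$, $\Gamma\cong\mathbb Z_{15}$ is represented by the pairs with $y$ even and $8\mid i$. Its isometries are $\pm1,\pm4$. For $N=8$, $\Gamma\cong\mathbb Z_2^3$ has the orthogonal basis $(s,0),(c,0),(0,4)$, each with $h=\frac34$. Let $\varphi_0$ exchange the last two basis elements.

**Theorem 2.2.** *For $r\ge2$, the physical invariants of $A_r^{(1)}$ at level 4 are exactly:*

- *for all $r$: $\ C^cI[\mathcal J_d]$, where $c=0,1$ and $d\mid r+1$;*
- *for $r=3$: $\ \mathcal E_4$;*
- *for $r=5$: the four invariants $\mathcal E[\pm1]$, $\mathcal E[\pm4]$;*
- *for $r=7$: $\ \mathcal E[1]$, $\mathcal E[\varphi_0]$ and $\mathcal E^{(7,4)}$.*

## 3. Galois, Verlinde and Gauss

In this section $M$ is a physical invariant of any $A_r^{(1)}$ at level $k\ge2$. So then are $M^T$ and $MC$, and all three have the same weights coupled to the vacuum. Let $P$ and $Q$ be the weight and root lattices, $W$ the Weyl group and $\rho$ the Weyl vector. Up to constant factors,

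$$T_{\lambda,\lambda}=e^{\pi i|\lambda+\rho|^2/n},\qquad S_{\lambda,\mu}=\sum_{w\in W}\det(w)\,e^{-2\pi i(w(\lambda+\rho)|\mu+\rho)/n}.\tag{3.1}$$

The matrix $S$ is unitary and symmetric, $S^2=C$, and $S_{0,\lambda}>0$. Also $S_{J\lambda,\mu}=e^{2\pi i\,t(\mu)/N}S_{\lambda,\mu}$. Hence

$$\sum_\lambda M_{0,\lambda}S_{\lambda,\mu}=\sum_\lambda S_{0,\lambda}M_{\lambda,\mu}\ge0,\tag{3.2}$$

with equality only if column $\mu$ of $M$ vanishes. By [8, Lemma 3.1(a)],

$$M_{J^a0,J^b0}\ne0\ \Longrightarrow\ M_{J^a\lambda,J^b\mu}=M_{\lambda,\mu}\ \text{ for all }\lambda,\mu.\tag{3.3}$$

Let $\ell$ be prime to $2Nn$. Write $\ell(\lambda+\rho)\in w(\sigma_\ell\lambda+\rho)+nQ$ with $\sigma_\ell\lambda\in P_+$. The *parity* of $\lambda$ is

$$\epsilon_\ell(\lambda)=\det w=\operatorname{sign}\prod_{\alpha>0}\sin\big(\pi\ell(\lambda+\rho|\alpha)/n\big).\tag{3.4a}$$

The Galois symmetry [4,14] says that

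$$M_{\sigma_\ell\lambda,\sigma_\ell\mu}=M_{\lambda,\mu},\qquad M_{\lambda,\mu}\ne0\ \Longrightarrow\ \epsilon_\ell(\lambda)=\epsilon_\ell(\mu).\tag{3.4b}$$

In particular $M$ commutes with the diagonal matrices $\epsilon_\ell$. Following [10], call $\lambda$ a *candidate* if it has the same $T$-eigenvalue and the same parities as the vacuum. Only candidates can couple to the vacuum.

Put $\phi_\mu(\lambda)=S_{\mu,\lambda}/S_{0,\lambda}$. Verlinde's formula and the Perron-Frobenius theorem give

$$|\phi_\mu(\lambda)|^2=\sum_\kappa N_{\kappa,\mu}^\mu\,\phi_\kappa(\lambda),\qquad|\phi_\kappa(\lambda)|\le\phi_\kappa(0).\tag{3.5}$$

The fusion coefficient $N_{\kappa,\mu}^\mu$ depends only on the $J$-orbit of $\mu$. It is at most the multiplicity of $\kappa$ in the tensor product $\mu\otimes C\mu$ of $A_r$-modules.

**Lemma 3.1.** (a) *For every $\mu\in P_+$,*

$$\sum_{\lambda,\nu}M_{\lambda,\nu}S_{0,\lambda}S_{0,\nu}\,|\phi_\mu(\lambda)-\phi_\mu(\nu)|^2=\sum_\kappa(M_{\kappa,0}+M_{0,\kappa})N_{\kappa,\mu}^\mu-2M_{\mu,\mu}.\tag{3.6}$$

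(b) *Suppose $\mu$ is not a simple current and $M_{\mu,\mu}\ne0$. Suppose also that $N_{\kappa,\mu}^\mu=0$ for every $\kappa\ne0$ coupled to the vacuum. Then $M$ is of $\mathcal{ADE}_7$-type.*

*Proof.* (a) The equation $SMS^\dagger=M$ reads

$$\sum_{\lambda,\nu}M_{\lambda,\nu}S_{0,\lambda}S_{0,\nu}\,\phi_\kappa(\lambda)\phi_{\kappa'}(\nu)^*=M_{\kappa,\kappa'}.$$

Expand the square in (3.6) and apply (3.5).

(b) The right side of (3.6) is $2-2M_{\mu,\mu}\le0$, so every term on the left vanishes. Thus $\phi_\mu(\lambda)=\phi_\mu(0)$ for each $\lambda$ coupled to the vacuum. By (3.5), $\phi_\kappa(\lambda)=\phi_\kappa(0)$ whenever $N_{\kappa,\mu}^\mu\ne0$.

For the adjoint weight $\kappa$, this coefficient is one less than the number of nonzero extended Dynkin labels of $\mu$ [8, (6.1)], so it is nonzero. The first fundamental weight $\omega_1$ obeys $|\phi_{\omega_1}|^2=1+\phi_\kappa$. Hence $|\phi_{\omega_1}(\lambda)|=\phi_{\omega_1}(0)$.

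Now $|\phi_{\omega_1}(\lambda)|$ is the modulus of a sum of $N$ distinct $n$th roots of unity, whose successive gaps are the extended labels of $\lambda+\rho$. This modulus is maximal only when the roots are consecutive. So $\lambda$ is a simple current. ∎

To use this lemma we need nonzero diagonal entries. Equation (3.4b) gives some, and the next lemma will give more. For $\xi\in P$, let $e(\xi)$ be $\det(w)$ times the basis vector of $\lambda$ if $\xi\in w(\lambda+\rho)+nQ$. Put $e(\xi)=0$ if there is no such $\lambda\in P_+$. Let $\eta=e^{-2\pi i/3}$.

**Lemma 3.2.** *Suppose $n=3m$ and $3\nmid N$. Then*

$$G\,e(\xi)=\sum_{\beta\in Q/3Q}\eta^{|\beta|^2}e(\xi+m\beta)\tag{3.7}$$

*defines a nonzero multiple of a unitary operator, and $MG=GM$.*

*Proof.* For $\zeta\in P$ we have $N^2\zeta\in Q$, and $N^2\equiv1$ (mod 3). Completing the square gives

$$\sum_\beta\eta^{|\beta|^2+(\beta|\zeta)}=\eta^{-N^2|\zeta|^2}\sum_\beta\eta^{|\beta|^2}.$$

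The Gauss sum on the right is nonzero, because $Q/3Q$ is nondegenerate. Apply $S$ to the right side of (3.7), and use this identity in (3.1). We find that $G$ is a nonzero multiple of $S^{-1}T^{2N^2m}S$. ∎

## 4. The proof of Theorem 2.1

Until section 8 we take $N=4$, so $n=k+4$. We use the coordinates of $D_3$. If $\lambda+\rho$ has Dynkin labels $(a,b,c)$, write $\lambda=[x,y,z]$, where

$$x=\tfrac12(a+2b+c),\qquad y=\tfrac12(a+c),\qquad z=\tfrac12(c-a).$$

Then $P_+$ consists of the triples, all integral or all half-odd, with $x>y>|z|$ and $x+y<n$. The vacuum is $[2,1,0]$. We have $C[x,y,z]=[x,y,-z]$ and $J^2[x,y,z]=[n-x,y,-z]$.

By (3.1), a candidate has integer coordinates with odd sum, and

$$D(\lambda):=\tfrac12(x^2+y^2+z^2-5)\equiv0\pmod n.\tag{4.1}$$

Let $\|j\|$ be the distance from $j$ to $n\mathbb Z$. For integer coordinates, (3.4a) becomes

$$\epsilon_\ell[x,y,z]=\operatorname{sign}\,(\|\ell x\|-\|\ell y\|)(\|\ell x\|-\|\ell z\|)(\|\ell y\|-\|\ell z\|).\tag{4.2}$$

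This depends only on $\ell$ mod $n$, so any $\ell$ prime to $n$ may be used. The vacuum has parity $+1$ exactly when $\|\ell\|<n/3$. We write $[x,y,z]_\ell$ to record that the parity at $\ell$ differs from that of the vacuum. Such a weight is not a candidate.

At $n=5$ every weight is a simple current. Every physical invariant is also of $\mathcal{ADE}_7$-type at the following heights:

- odd $n\ge7$, and even $n\ge26$ prime to 3 (Proposition 5.1);
- multiples $n\ge24$ of 6 (Proposition 6.1);
- $n=6,14,16,18,20,22$ (Lemma 7.1).

This leaves $n=8,10,12$. There Proposition 7.3 shows that the only other physical invariants are $\mathcal E_4$, $\mathcal E_6$, $C\mathcal E_6$ and $\mathcal E_8$. Theorem 2.1 then follows from the result of [8] quoted in section 2.

## 5. Heights not divisible by 6

**Proposition 5.1.** *Suppose $n\ge7$ is odd, or $n\ge26$ is even and prime to 3. Then every physical invariant is of $\mathcal{ADE}_7$-type.*

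*Proof.* For odd $n$ take $\mu=\sigma_{n+2}0$, which lies in the $J$-orbit of $(111)$. For even $n$ take $\mu=\sigma_30=(222)$. By (3.4b), $M_{\mu,\mu}=1$.

If $N_{\kappa,\mu}^\mu\ne0$, then $\kappa=[x,y,z]$ lies below $(222)$, respectively $(444)$, in the dominance order. Thus

$$x\le6,\ \ x+y+|z|\le9\quad(n\text{ odd});\qquad x\le10,\ \ x+y+|z|\le15\quad(n\text{ even}).$$

By Lemma 3.1(b) it is enough to show that no such $\kappa\ne0$ is a candidate. We may take $z\ge0$. Table 1 lists the larger of the two sets.

*Table 1.*

| $x$ | $(y,z)\!:D$ |
|---|---|
| 3 | (2,0):4 |
| 4 | (1,0):6, (2,1):8, (3,0):10, (3,2):12 |
| 5 | (2,0):12, (3,1):15, (4,0):18, (4,2):20 |
| 6 | (1,0):16, (2,1):18, (3,0):20, (3,2):22, (4,1):24, (4,3):28, (5,0):28, (5,2):30, (5,4):36 |
| 7 | (2,0):24, (3,1):27, (4,0):30, (4,2):32, (5,1):35, (5,3):39, (6,0):40, (6,2):42 |
| 8 | (1,0):30, (2,1):32, (3,0):34, (3,2):36, (4,1):38, (4,3):42, (5,0):42, (5,2):44, (6,1):48, (7,0):54 |
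| 9 | (2,0):40, (3,1):43, (4,0):46, (4,2):48, (5,1):51, (6,0):56 |
| 10 | (1,0):48, (2,1):50, (3,0):52, (3,2):54, (4,1):56, (5,0):60 |

For odd $n$, the conditions $n\mid D$ and $x+y<n$ leave only $[6,2,1]_2$ at $n=9$ and $[5,3,1]_2$ at $n=15$. For even $n$ they leave the following.

| $n$ | weights | $n$ | weights |
|---|---|---|---|
| 26 | $[10,3,0]_3$ | 44 | $[8,5,2]_{17}$ |
| 28 | $[6,4,3]_3,\ [6,5,0]_3,\ [9,6,0]_3,\ [10,4,1]_5$ | 46 | $[9,4,0]_5$ |
| 32 | $[7,4,2]_3,\ [8,2,1]_5$ | 50 | $[10,2,1]_9$ |
| 34 | $[8,3,0]_5$ | 52 | $[10,3,0]_5$ |
| 38 | $[8,4,1]_{11}$ | 56 | $[9,6,0]_5,\ [10,4,1]_5$ |
| 40 | $[7,6,0]_{11},\ [9,2,0]_9$ | | |

None of these is a candidate. ∎

## 6. Heights divisible by 6

Throughout this section $n=3m$, where $m\ge8$ is even.

**Proposition 6.1.** *At these heights every physical invariant is of $\mathcal{ADE}_7$-type.*

We will apply Lemma 3.1(b) to a weight in the $J$-orbit of $(m,0,0)$ or $(2m,0,0)$. Most of the work lies in showing that its diagonal entry is nonzero.

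*6.1. The 27 weights.* Label $\beta\in Q/3Q$ by its Dynkin labels mod 3, written $u=u_1u_2u_3\in\mathbb F_3^3$. Then

$$|\beta|^2\equiv q(u):=u_2(u_1+u_2+u_3)-u_1u_3\pmod3.$$

Put $f_u=e(\rho+m\beta)$. No $(\rho|\alpha)$ is divisible by $m$, so $\rho$ has trivial stabilizer in $W\ltimes mQ$. The $f_u$ are therefore, up to sign, the basis vectors of 27 distinct weights $\lambda_u$. Their span $V$ is invariant under $G$.

By (3.1), the $T$-eigenvalue of $\lambda_u$ is $\eta^{\delta(u)}$ times that of the vacuum, where

$$\delta(u)=u_2+m\,q(u)\in\mathbb F_3.$$

Next we compute parities. Let $\ell\equiv1$ (mod 6) be prime to $n$, and put $\theta=\ell/n$. Let $u_\alpha\in\{0,1,2\}$ be the residue of $(\beta|\alpha)$ mod 3. Evaluate the product in (3.4a) at $\rho+m\beta$, once for $\ell$ and once for 1. This gives

$$\epsilon_\ell(\lambda_u)/\epsilon_\ell(0)=(-1)^{\pi_\theta(u)},\qquad\pi_\theta(u)=\#\{\alpha>0:\ \{(\rho|\alpha)\theta\}+u_\alpha/3>1\},\tag{6.1}$$

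where $\{\cdot\}$ inside the condition is the fractional part.

Among the roots of height $d$, let $a_d$ count those with $u_\alpha=2$, and $b_d$ those with $u_\alpha\ne0$, both mod 2. These roots contribute $0$, $a_d$ or $b_d$ to $\pi_\theta$, according as $\{d\theta\}$ lies in the first, second or last third of $(0,1)$. This gives Table 2.

*Table 2.*

| $18\theta$ in | $\pi_\theta$ mod 2 | $18\theta$ in | $\pi_\theta$ mod 2 |
|---|---|---|---|
| (0,2) | $0$ | (9,10) | $a_1+a_3$ |
| (2,3) | $a_3$ | (10,12)\* | $a_1+b_3$ |
| (3,4) | $a_2+a_3$ | (12,14)\* | $b_1+a_2$ |
| (4,6)\* | $a_2+b_3$ | (14,15) | $b_1+a_2+a_3$ |
| (6,8)\* | $a_1+b_2$ | (15,16) | $b_1+b_2+a_3$ |
| (8,9) | $a_1+b_2+a_3$ | (16,18)\* | $b_1+b_2+b_3$ |

We have $Cf_u=f_{\bar u}$, where $\bar u=u_3u_2u_1$. Up to this reversal there are 18 labels, listed in Table 3.

*Table 3.*

| $u$ | $a_1b_1a_2b_2a_3b_3$ | $q$ | $u$ | $a_1b_1a_2b_2a_3b_3$ | $q$ |
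|---|---|---|---|---|---|
| 000 | 000000 | 0 | 101 | 000011 | 2 |
| 100 | 010101 | 0 | 202 | 000001 | 2 |
| 200 | 111111 | 0 | 102 | 101000 | 1 |
| 010 | 010001 | 1 | 111 | 010000 | 2 |
| 020 | 110011 | 1 | 222 | 110000 | 2 |
| 110 | 001011 | 2 | 121 | 110001 | 1 |
| 220 | 001001 | 2 | 212 | 010011 | 1 |
| 120 | 101100 | 0 | 112 | 111101 | 2 |
| 210 | 100100 | 0 | 221 | 010111 | 2 |

The labels with $\delta=0$ are $000,100,200$, together with

$$\begin{cases}101,\,202,\,102& \text{if } m\equiv0,\\ 020,\,110,\,111,\,121,\,112& \text{if } m\equiv1,\\ 010,\,220,\,222,\,212,\,221& \text{if } m\equiv2\pmod 3.\end{cases}$$

Let $F_u$ be the sum of the $f_v$ over the set $\{u,\bar u\}$. The $F_u$ form a basis of the $C$-fixed subspace $V^+\subset V$. Let $M'$ be the operator on $V^+$ given by $M$ followed by orthogonal projection. It commutes with $G$, $T$ and every $\epsilon_\ell$.

Given some values of $\ell$, divide the 18 labels into *classes* according to $\delta$ and these parities. Then $M'$ preserves the span of each class. In particular, if $u$ is *alone* in its class, then $F_u$ is an eigenvector.

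Each eigenspace $X$ of $M'$ is invariant under $G$ and under the projection onto each class $\mathcal K$. So by (3.7),

$$F_w\in X\ \Longrightarrow\ \sum_{v\in\mathcal K}g(v,w)F_v\in X,\qquad\text{where } g(v,w)=\sum_{w'\in\{w,\bar w\}}\eta^{q(v-w')}.\tag{6.2}$$

Note that $g(v,w)\ne0$ whenever $w=\bar w$.

*6.2. The diagonal entry.* Put $u^*=100$ if $m\equiv1$ (mod 3), and $u^*=200$ otherwise.

**Lemma 6.2.** $M'F_{u^*}=F_{u^*}$.

*Proof.* If $000$ is alone, its eigenvalue is $M_{0,0}=1$. If $u^*$ is alone as well, the lemma follows from (6.2) with $w=000$.

*The generic case.* Suppose each of the five starred intervals of Table 2 is reached by some $\ell\equiv1$ (mod 6) prime to $n$. The five corresponding forms determine $a_1,b_1,a_2,b_2,b_3$. By Table 3, $000$ is then alone. Also $100$ can share a class only with $221$, and $200$ only with $112$. Since $\delta(221)=2+2m$ and $\delta(112)=1+2m$, the label $u^*$ is alone.

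A starred interval contains at least $\lfloor n/54\rfloor$ consecutive terms $\ell$ of the progression $1+6\mathbb Z$. Let $s$ be the number of primes $p\ge5$ dividing $n$. If $s\le2$, then among any $s+1$ consecutive terms one is prime to $n$. If $s\ge3$, inclusion-exclusion gives at least

$$\frac n{54}\prod_p\Big(1-\frac1p\Big)-2^s\ \ge\ \frac19\prod_p(p-1)-2^s\ >\ 0$$

terms prime to $n$.

This leaves eleven heights. Five of them are still generic:

| $n$ | $\ell$ |
|---|---|
| 48 | 13, 19, 31, 37, 43 |
| 66 | 19, 25, 37, 49, 61 |
| 78 | 19, 31, 49, 55, 73 |
| 84 | 19, 31, 55, 61, 79 |
| 102 | 25, 37, 61, 73, 97 |

The other six are $24,30,36,42,60,90$. In what follows, the vectors produced by (6.2) are given up to scalars.

*$n=42$ and $60$.* Take $\ell=25$, respectively $37$. The form $a_1+b_3$ separates $\{000,200\}$ from the other labels with $\delta=0$. Then $\ell=19$, respectively $7$, separates $000$ from $200$. So both are alone.

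*$n=24$.* Take $\ell=7,13,19$. Then $000$ and $222$ are alone, so both have eigenvalue 1. The set $\{200,220\}$ is a class. On it, $w=000$ and $w=222$ give the independent vectors $(1,\eta^2)$ and $(\eta^2,1)$. So $F_{200}$ has eigenvalue 1.

*$n=36$ and $90$.* Take $\ell=7,13,31$, respectively $19,31,79$. Then $\{000,202\}$ is a class, and $100,200,101,102$ are alone. Using $w=101$, these four have a common eigenvalue $c$. On $\{000,202\}$, the labels $w=101,100,102$ give

$$(1,1),\qquad(1,\eta),\qquad(\eta,1).\tag{6.3}$$

Any two of these are independent. So $F_{000}$ has eigenvalue $c$, and $c=M_{0,0}=1$.

*$n=30$.* Take $\ell=7,13,19$. Then $222$ and $100$ are alone, with a common eigenvalue $c$. On the class $\{020,121\}$ they give $(1,1)$ and $(\eta^2,1)$. So $F_{020}$ and $F_{121}$ also have eigenvalue $c$. On the class $\{000,200,111,112\}$, the labels $w=222,020,121,100$ give

$$(1,1,1,1),\quad(\eta,1,\eta,\eta^2),\quad(\eta,\eta^2,\eta,1),\quad(2,-\eta,2\eta^2,-\eta).$$

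The first three span the hyperplane where the first and third entries agree, and the fourth lies outside it. Again $F_{000}$ has eigenvalue $c$, and $c=1$. ∎

*6.3. The fusion condition.*

**Lemma 6.3.** *If $(i,0,i)$ is a candidate and $1\le i\le m$, then $(n,i)$ is $(36,9)$, $(90,15)$ or $(90,27)$.*

*Proof.* The weight is $[i+2,i+1,0]$, and $D=i(i+3)$. By (4.1), $i=3j$ with $m\mid3j(j+1)$. Its parity is the sign of $\sin(\pi\ell(2i+3)/n)\sin(\pi\ell/n)$. Comparing with $i=0$, we get

$$\cos(2\pi\ell j/m)>\cos(2\pi\ell(j+1)/m)\qquad\text{for all $\ell$ prime to }m.$$

Let $e$ and $d$ be the orders of $j$ and $j+1$ in $\mathbb Z_m$. Both are at least 3, since $0<j<j+1<m/2$. Their least common multiple is $m$ and their product divides $3m$, so $\gcd(d,e)\mid3$. Up to sign, the residues of $\ell$ mod $d$ and mod $e$ can therefore be chosen independently. Hence

$$\cos(2\pi a/e)>\cos(2\pi/d)\ge-\tfrac12\qquad\text{for all $a$ prime to }e.$$

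The least value of the left side is $\frac12$ for $e=6$, is $0$ for $e=4$, and is $\cos(3\pi/5)$ for $e=10$. For all other $e\ge3$ it is at most $-\frac12$. As $m\ge8$, the pair $(e,d)$ is $(4,3)$, $(6,5)$ or $(10,3)$. These give $(m,j)=(12,3)$, $(30,5)$ and $(30,9)$. ∎

**Lemma 6.4.** *At $n=90$, the weight $\kappa=(15,0,15)$ is not coupled to the vacuum.*

*Proof.* We may assume $\kappa$ is a candidate. The numbers $(\kappa+\rho|\alpha)$ are $16,1,16,17,17,33$, and none is divisible by 30. So the vectors $e(\kappa+\rho+30\beta)$ span a second $G$-invariant space $V'$ of dimension 27. Those with the $T$-eigenvalue of the vacuum are the ones with $u_2=0$.

Their parities are found as in (6.1), with $\kappa+\rho$ in place of $\rho$. The comparison with $\ell=1$ now adds a term $a_3$, because $33/90>1/3$. At $\ell=13$ and $31$ the exponents are

$$(a_2+b_3+a_3,\ a_1+b_2)\ \text{ on }V',\qquad(a_3,\ a_1+b_2)\ \text{ on }V.$$

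On $V$, the labels $100$ and $102$ give $(0,1)$. On $V'$, no label with $u_2=0$ gives $(0,1)$.

Let $X$ be the set of $f\in V^+$ with $Mf\perp V'$. We have just shown that it contains $F_{100}$ and $F_{102}$. It is invariant under $G$, $T$ and the $\epsilon_\ell$, so (6.2) applies to it. By (6.3), $F_{000}\in X$, and hence $M_{\kappa,0}=0$. The same argument applies to $M^T$. ∎

*Proof of Proposition 6.1.* Let $\mu=\lambda_{u^*}$. Lemma 6.2 gives $M_{\mu,\mu}+(MC)_{\mu,\mu}=1$. Replacing $M$ by $MC$ if necessary, we have $M_{\mu,\mu}=1$.

For $u^*=100$ we can take $\beta=4\omega_1$, so $\mu$ is in the $J$-orbit of $(m,0,0)$. For $u^*=200$ we can take $\beta=8\omega_1$, so $\mu$ is in the $J$-orbit of $(2m,0,0)$, which also contains $(0,0,m-4)$.

The product $(j,0,0)\otimes(0,0,j)$ is the sum of the $(i,0,i)$ with $i\le j$. So $N_{\kappa,\mu}^\mu\ne0$ forces $\kappa=(i,0,i)$ with $i\le m$. At $n=36$ and $90$ it forces $i\le m-4$. By Lemmas 6.3 and 6.4, no such $\kappa\ne0$ is coupled to the vacuum. Now apply Lemma 3.1(b). ∎

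## 7. Anomalous levels

It remains to treat the even heights $6\le n\le22$.

*7.1. The vacuum row.* Call a vector $R\in\mathbb Z_{\ge0}^{P_+}$ *admissible* if:

- it is supported on candidates, with $R_0=1$ and $CR=R$;
- every entry of $SR$ is non-negative;
- $J^jR=R$ whenever $R_{J^j0}\ne0$.

By (3.2) and (3.3), the vacuum row and column of a physical invariant are admissible.

**Lemma 7.1.** *Let $n\le22$ be even, and let $R$ be admissible and not supported on simple currents. Then $n=8$, $10$ or $12$, and $R=B_0$.*

*Proof.* The candidates are permuted by $C$ and $J^2$, so we may take $n/2\ge x>y>z\ge0$. Table 4 lists all such solutions of (4.1), other than simple currents. There are none at $n=6$. The simple currents satisfying (4.1) are all four at $n=12,20$, and otherwise just $0$ and $J^20$.

*Table 4.*

| $n$ | excluded by parity | remaining |
|---|---|---|
| 8 | | $[4,2,1]$ |
| 10 | $[5,4,2]_3$ | $[4,3,0]$ |
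| 12 | $[4,3,2]_5$ | $[5,2,0],\ [6,4,1]$ |
| 14 | $[7,6,2]_3$ | $[6,4,3],\ [6,5,0]$ |
| 16 | $[6,1,0]_3,\ [7,4,2]_5,\ [7,6,4]_3,\ [8,6,1]_3$ | $[8,2,1]$ |
| 18 | $[6,2,1]_5,\ [6,5,4]_5,\ [9,8,2]_5$ | $[5,4,0],\ [8,3,2],\ [8,7,0],\ [8,7,6]$ |
| 20 | $[5,4,2]_7,\ [6,3,0]_3,\ [7,6,0]_3,\ [8,6,5]_7,\ [10,4,3]_3,\ [10,5,0]_7,\ [10,7,4]_3$ | $[9,2,0],\ [10,8,1]$ |
| 22 | $[6,3,2]_9,\ [9,8,6]_3,\ [10,6,1]_5,\ [11,4,0]_9,\ [11,10,2]_5$ | $[8,5,2],\ [10,9,0]$ |

Put $c(j)=2\cos(2\pi j/n)$. For $\lambda=[x,y,z]$ and $\mu=[a,b,0]$, equation (3.1) shows that $S_{\lambda,\mu}$ is a fixed positive multiple of

$$s_\mu(\lambda)=-\det\begin{pmatrix}c(ax)&c(bx)&1\\ c(ay)&c(by)&1\\ c(az)&c(bz)&1\end{pmatrix}.$$

This is unchanged when $C$ or $J^2$ is applied to $\lambda$. To two decimals we find:

| $n$ | $\mu$ | $s_\mu(0)$ | $s_\mu$ on the remaining weights of Table 4 |
|---|---|---|---|
| 14 | $[3,1,0]$ | 0.42 | $-4.89,\ -7.19$ |
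| 16 | $[3,2,0]$ | 0.47 | $-5.19$ |
| 18 | $[5,1,0]$ | 0.63 | $-4.74,\ -8.64,\ -5.37,\ -1.82$ |
| 20 | $[3,2,0]$ | 0.14 | $-3.39,\ -3.39$ |
| 22 | $[5,1,0]$ | 0.23 | $-5.82,\ -8.10$ |

The simple currents contribute at most $2s_\mu(0)$ to $\sum_\lambda R_\lambda s_\mu(\lambda)$, or $4s_\mu(0)$ when $n=20$. Any further weight makes the sum negative. This disposes of $n\ge14$.

Now let $k=4,6,8$. By Table 4 the candidates all lie in the support of $B_0$. This consists of two free orbits, $H0$ and $H\lambda$. Let $L$ be the union of the supports of the $B_y$. The vector $SB_0$ is a combination of the $B_y$, so it vanishes off $L$.

Put $\mu_0=(010)$ for $k=4$, and $\mu_0=(101)$ for $k=6,8$. Its conformal weight is $\frac5{16},\frac25,\frac13$ respectively, so $\mu_0\notin L$. The entry $S_{\kappa,\mu_0}$ is constant as $\kappa$ runs over an $H$-orbit. Hence $S_{\lambda,\mu_0}=-S_{0,\mu_0}$.

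Let $H'\subset H$ be the group of simple currents occurring in $R$. The inequality $(SR)_{\mu_0}\ge0$ says that $R$ has total multiplicity at most $|H'|$ on $H\lambda$. So $R$ is the indicator of $H'0\cup H'\lambda'$ for some $\lambda'\in H\lambda$. We must show that $H'=H$. Suppose not.

- For $k=4$ we have $C\lambda'\ne\lambda'$, which contradicts $CR=R$.
- For $k=6$, $\lambda'$ is $(222)$ or $(202)$. The ratio $S_{\lambda',\mu}/S_{0,\mu}$ is $-4.24$ at $\mu=(100)$ in the first case, and $-1.62$ at $\mu=(110)$ in the second. So $(SR)_\mu<0$.
- For $k=8$, we have $H'\subset\langle J^2\rangle$ and $\lambda'=J^j(121)$. The ratio is $13.93\,(-1)^j$ at $\mu=(010)$, and $-3.73\,(-1)^j$ at $\mu=(200)$. One of these gives $(SR)_\mu<0$. ∎

*7.2. The rest of the matrix.* Let $k=4,6$ or $8$, and let $\mathcal B$ be the span of the $B_y$.

**Lemma 7.2.** *Let $U$ be a subspace invariant under $S$ and $T$, whose vectors are supported on $L$. Then $U\subset\mathcal B$.*

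*Proof.* We may assume $U\supset\mathcal B$. Every weight of $L$ has $t\equiv0$ (mod $|H|$), so every vector of $U=SU$ is $H$-invariant.

Fix a $T$-eigenvalue, and consider the $H$-invariant vectors supported on $L$ with that eigenvalue. By (2.1), modulo $\mathcal B$ they span at most one dimension. When this quotient is nonzero, it is spanned by some $J^j\langle\kappa\rangle$. Here $\kappa$ is $(000)$, or $(212)$ or $(303)$ at $k=6$, or $(303)$ at $k=8$.

If $U\ne\mathcal B$, then $U$ contains such an orbit sum. Its image under $S$ must vanish at $\mu_0$, so $\phi_{\mu_0}(\kappa)=0$. But in the four cases $\phi_{\mu_0}(\kappa)$ is positive, $-1$, $-1$ and $1-\sqrt3$. ∎

Write $\dim R=\sum_\lambda R_\lambda S_{0,\lambda}/S_{0,0}$. For $k=4,6,8$ we have

$$\dim B_0\approx13.7,\quad37.9,\quad211.9.\tag{7.1}$$

We also need a standard remark. Suppose $M^e$ satisfies (1.1) for the modular data of a finite abelian group $\Gamma$ with a quadratic form $h$ vanishing only at $0$. The argument for (3.3) shows that $M^e$ is the indicator of a subgroup of $\Gamma\times\Gamma$. This subgroup has order $|\Gamma|$, because $(SM^eS^\dagger)_{0,0}=1$. By $T$-invariance it is the graph of an isometry.

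**Proposition 7.3.** *At $k=4,6,8$, a physical invariant $M$ not of $\mathcal{ADE}_7$-type is $\mathcal E_4$, $\mathcal E_6$, $C\mathcal E_6$ or $\mathcal E_8$.*

*Proof.* By (3.2) at $\mu=0$, the vacuum row and column have equal dimension. One of them is $B_0$, by Lemma 7.1. By (7.1) the other cannot be supported on simple currents, so it is $B_0$ too.

By (3.2), the rows and columns of $M$ indexed outside $L$ vanish. Lemma 7.2 then puts the images of $M$ and $M^T$ inside $\mathcal B$.

For $k=4,8$, the space $\mathcal B$ has the basis $B_0,B_v,B_s$, with distinct $T$-eigenvalues. So $M$ is a combination of the three matrices $B_yB_y^T$. Equation (3.2) determines the coefficients from the vacuum row. Hence $M=\mathcal E_k$.

For $k=6$, each $B_y$ contains, with multiplicity 1, a weight lying in no other. So $M=\sum M^e_{y,y'}B_yB_{y'}^T$ for a unique $M^e$, and this is a physical invariant of $A_9^{(1)}$ at level 1. By the remark above it is the graph of an isometry of $\mathbb Z_{10}$, that is, of $y\mapsto\pm y$. ∎

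This completes the proof of Theorem 2.1.

## 8. Level 4

We now prove Theorem 2.2. Let $M$ be a physical invariant of $A_r^{(1)}$ at level 4, with $N=r+1\ge3$.

*8.1. Generic ranks.* Suppose that every $\kappa$ with $t(\kappa)\equiv0$ (mod $N$) which is coupled to the vacuum is a simple current. We claim that $M$ is then of $\mathcal{ADE}_7$-type.

As $n\ge7$, there is an $\ell\not\equiv\pm1$ (mod $n$) prime to $2Nn$. Put $\mu=\sigma_\ell0$, so $M_{\mu,\mu}=1$. The extended labels of $\mu+\rho$ are the gaps of the subset $\ell\cdot\{1,\dots,N\}$ of $\mathbb Z_n$. Its complement is a four-term progression of step $\ell$. This is not an interval, and no nonzero translation preserves it. So $\mu$ is not a simple current, and no $J^j\ne1$ fixes it. Since $N_{\kappa,\mu}^\mu\ne0$ forces $t(\kappa)\equiv0$, Lemma 3.1(b) proves the claim.

To check the hypothesis of the claim we use the rank-level contraction of invariants (compare [11]). The branching rule quoted in section 2 gives

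$$SK_i\tilde S=\sum_jS^{(1)}_{i,j}K_j,\qquad TK_i\tilde T=T^{(1)}_{i,i}K_i,\tag{8.1}$$

where $S^{(1)},T^{(1)}$ belong to $A_{4N-1}^{(1)}$ at level 1. So $\tilde M=\sum_iK_i^TMK_i$ commutes with $\tilde S$ and $\tilde T$. By (2.2),

$$\tilde M_{\tau_i\lambda,\tau_i\mu}=\sum_{j\in\mathbb Z_N}M_{J^j\lambda,J^j\mu},$$

and all other entries vanish. By (3.3), each entry is divisible by $\tilde M_{0,0}$. Thus $\tilde M/\tilde M_{0,0}$ is a physical invariant of $A_3^{(1)}$ at level $N$.

If $t(\kappa)\equiv0$ and $M$ couples $\kappa$ to the vacuum, then $\tilde M$ couples $\tau_0\kappa$ to the vacuum. For $N\ne4,6,8$, Theorem 2.1 shows that $\tau_0\kappa$ is a simple current, and hence so is $\kappa$. So $M$ is of $\mathcal{ADE}_7$-type. The case $N=4$ is part of Theorem 2.1.

*8.2. The cases $N=6,8$.* By (8.1), $S$ acts on the vectors $B_\gamma$ by the Fourier transform of $(\Gamma,h)$. Also $T$ acts on them by $e^{2\pi ih}$, up to a common scalar. So each $\mathcal E[\varphi]$ is a physical invariant.

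Conversely, suppose $M$ is not of $\mathcal{ADE}_7$-type. Let $R$ be its vacuum row or column, and let $R^\circ$ be the part of $R$ with $t\equiv0$. Then

$$N\,(SR^\circ)_\mu=\sum_{j\in\mathbb Z_N}(SR)_{J^j\mu}\ \ge\ (SR)_\mu\ \ge\ 0.\tag{8.2}$$

On the weights with $t\equiv0$, the map $\tau_0$ preserves fusion and conjugation [13, Theorem 5.1]. For such $\lambda$ we also have $S_{\lambda,\mu}=\sqrt{4/N}\,\tilde S^*_{\tau_0\lambda,\tau_i\mu}$ [8, (4.2b)]. Together with 8.1 and (8.2), this shows that $\tau_0R^\circ$ is admissible.

By the claim in 8.1 and Lemma 7.1, $\tau_0R^\circ=B_0$ for at least one of the two choices of $R$. If $R^\circ$ were supported on simple currents for the other choice, (8.2) would give $\dim R\le4N$ for it. This contradicts (7.1), since the row and column have equal dimension. So $\tau_0R^\circ=B_0$ for both.

By (3.2) and (8.2), $M$ is now supported on the weights which the $\tau_i$ map into $L$. Let $U$ be the image of $M$ or of $M^T$. By (8.1), Lemma 7.2 applies to $\sum_iK_i^TU$. Since $K_iK_i^T$ is the projection onto the weights with $t\equiv i$, it follows that $U$ lies in the span of the $B_\gamma$.

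For $N=6$, each of the fifteen $B_\gamma$ contains, with multiplicity 1, a weight lying in no other. Moreover $h$ vanishes only at $0$. As in Proposition 7.3, $M=\mathcal E[\varphi]$ for an isometry $\varphi$.

For $N=8$, write $y$ for $(y,0)$ and $y'$ for $(y,4)$. The distinct vectors $B_\gamma$ are indexed by $0,v,s,0',v',s'$, and have $h=0,\frac12,\frac34,\frac34,\frac14,\frac12$. They are indicators of disjoint sets and have equal dimension.

In this basis $M$ is a non-negative integer matrix. By (3.2), its row and column sums are 2 at $s$ and $s'$, and 1 elsewhere. So its $1\times1$ blocks at $0$ and $v'$ equal 1. Its blocks on $(0',s)$ and on $(v,s')$ are each

$$\begin{pmatrix}1&0\\0&2\end{pmatrix}\quad\text{or}\quad\begin{pmatrix}0&1\\1&1\end{pmatrix}.$$

The first choice in both blocks is $\mathcal E[1]$, and the second in both is $\mathcal E[\varphi_0]$. A mixed choice differs from one of these by $\pm ww^T$, where $w=B_s-B_{0'}$. It commutes with $S$ only if $w$ is an eigenvector of $S$. But $Sw$ has a nonzero component along $B_v$, because the bicharacter of $\Gamma$ takes the value $-1$ on $(v,s)$ and $+1$ on $(v,0')$. This proves Theorem 2.2. ∎

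## 9. Conclusion

The classification for $A_2^{(1)}$ in [7] first finds, at every level, all weights which can couple to the vacuum. Lemma 3.1 avoids that step. For $A_3^{(1)}$ at heights above 22, we needed the parity rule only on the short list of Table 1, on the weights $(i,0,i)$, and on one or two sets of 27 weights.

The problem for general $(r,k)$ is not solved here. Lemma 3.1 holds in every rank, and the identity (3.6) holds for any unitary modular data. The obstacle is that the space $V$ has dimension $3^r$, while there are fewer than $n$ parities available to separate its weights. When $k$ is comparable to $r$, a further idea seems to be needed.
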